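\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs,times}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\par\smallskip\noindent\emph{Proof.}}{\hfill$\square$\par\medskip}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\bH{{\mathbb H}}
\def\bK{{\mathbb K}}
\def\bL{{\mathbb L}}
\def\O{{\mathscr O}}
\def\cD{{\mathscr D}}
\def\cE{{\mathscr E}}
\def\cF{{\mathscr F}}
\def\cP{{\mathscr P}}
\def\cX{{\mathscr X}}
\def\CH{{\mathrm{CH}}}
\def\Pic{{\mathrm{Pic}}}
\def\Sym{{\mathrm{Sym}}}
\def\Hdg{{\mathrm{Hdg}}}
\def\cl{{\mathrm{cl}}}
\def\ev{{\mathrm{ev}}}
\def\Image{\operatorname{Im}}
\def\ve{\varepsilon}
\def\lra{\longrightarrow}
\def\ot{\otimes}
\def\op{\oplus}
\def\ol#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}
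\def\wh#1{\widehat{#1}}

\begin{document}
\title{Abel-Jacobi images of fibrations over very general rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We pull back a projective family over a weighted projective space along a very general
rational curve of degree at least $3$. We prove that the Deligne class of every algebraic
cycle on the pull-back is the sum of a class from the original family and a class supported
on fibers. This gives generators and relations for Abel-Jacobi images of infinite rank,
namely those of very general quartic K3 fibrations and of fiber squares of very general
elliptic surfaces, when the Kodaira dimension is one.
\end{abstract}

\section{Introduction}
For a smooth complex projective variety $X$, Griffiths \cite{Gri} defined the
{\it Abel-Jacobi map}
\[
\Phi_X:\CH^r(X)_{\hom}\lra J^r(X)
\]
from homologically trivial cycles to the intermediate Jacobian. We tensor both groups
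with $\Q$. The map is onto for divisors and zero-cycles, but not in general, and the
{\it inversion problem} asks for a description of its image.

Two kinds of results are known when Jacobi inversion fails. The first kind says that the
image is zero. Green \cite{Gr2} and Voisin proved this for very general hypersurfaces of
degree $n$ in $\P^{2r}$ with $(r-1)(n-2)\geq4$. Nori's connectivity theorem \cite{No} leads to a
similar statement for complete intersections all of whose degrees are large \cite{GMS}.
The second kind says that the image has infinite rank. This was proved by Clemens \cite{Cl}
for very general quintic threefolds, by Voisin \cite{Vo1} for very general non-rigid
Calabi-Yau threefolds, and by Schoen \cite{Sc} for a fiber square of an elliptic modular
surface, using complex multiplication (CM) cycles (see also \cite{Li}).
These theorems exhibit many independent cycles, and leave open whether there are others.
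We know of no case in the literature where a countable Abel-Jacobi image of infinite
rank has been described by generators and relations.

\medskip

In this paper we solve the inversion problem for two classes of varieties fibered over $\P^1$.
First let
\[
X\subset\P^1\times\P^{2r-1}
\]
be a very general hypersurface of bidegree $(d,n)$ with $d\geq3$.
If $(r-1)(n-2)\geq3$ then $\Phi_X=0$. If $(r-1)(n-2)=2$, so that the fibers $X_t$ are quartic
surfaces or cubic fourfolds, then $\Image\Phi_X$ is spanned by cycles in the smooth fibers
(Theorem \ref{hyp-thm}). This leaves only the classical cases of fibrations in quadrics and cubic
surfaces. For quartic surfaces we also find all relations (Theorem \ref{K3-thm}):
\begin{equation}\label{intro-eq1}
\Image\Phi_X\cong\bigg(\bigoplus_{X_t\text{ smooth}}\Pic(X_t)_{\mathrm{prim}}\ot\Q\bigg)
\bigg/\bigoplus_D\Q .
\end{equation}
Here $D$ runs over those Noether-Lefschetz divisors in the space of quartics whose extra
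class is defined over $\C(D)$, and the relation given by $D$ is the sum of these classes over
the fibers which belong to $D$.

Next let $\cE\to\P^1$ be a very general elliptic surface with a section and with
$\chi(\O_\cE)\geq2$, and let $X$ be the blow-up of the nodes of $\cE\times_{\P^1}\cE$.
Then Schoen's CM cycles $z_t$ span the whole image (Theorem \ref{CM-thm}):
\begin{equation}\label{intro-eq2}
\Image\Phi_X\cong\bigoplus_{j_0}\bigg(\bigoplus_{j(t)=j_0}\Q z_t\bigg/\Q\sum_{j(t)=j_0}z_t\bigg),
\end{equation}
where $j_0$ runs over the $j$-invariants of CM elliptic curves.
The threefolds in \eqref{intro-eq1} and \eqref{intro-eq2} have Kodaira dimension one, and both
spaces are infinite dimensional. We make no claim about torsion or about the kernel of $\Phi_X$.

Both results come from one general statement, Theorem \ref{main}. Let $Y$ be any
smooth projective variety with a surjection onto a weighted projective space $P$, and let
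$u:X\to Y$ be its pull-back along a very general map $\P^1\to P$ of degree $d\geq3$.
The theorem says that in Deligne cohomology
\[
\cl(\CH^r(X))\subset u^*H^{2r}_\cD(Y,\Q(r))+(\text{classes supported on fibers of }X\to\P^1).
\]
The bound $d\geq3$ depends on neither $Y$ nor $r$, and it is sharp (Remark \ref{sharp}).
The closest earlier results concern weight one. Graber and Starr \cite{GS} showed that sections
of a family of abelian varieties over suitable very general curves of low degree extend
to the base (see also \cite{Fa}, \cite{Qu}).

As in \cite{Gr2} and \cite{No}, we spread a cycle out over a variety $T$ which dominates
the space of maps, and the difficulty is that nothing is known about $T$. Instead of
computing Koszul cohomology, we fiber $T\times\P^1$ over $P$ by evaluation. We show that, for
every $T$, the holomorphic forms of degree $<d$ on a general fiber come from $T$
(Theorem \ref{form-thm}). The reason is a comparison of degrees on the rational curves. The
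non-constant part of the Hodge bundle has degrees $\geq d$, by the positivity discovered by
Fujita \cite{Fu}, whereas the bundle of relative $k$-forms has degrees $\leq k$.
The relations are found by monodromy around loci where the cycles ramify, an idea which goes
back to \cite{Cl} and \cite{Sc}.

\medskip

\noindent{\bf Convention.}
Varieties are over $\C$. Cohomology groups, Chow groups and intermediate Jacobians have
rational coefficients. ``Very general'' means outside a countable union of locally closed
analytic subsets of positive codimension.

\section{Rational Curves in Weighted Projective Spaces}
\subsection{Spaces of maps}
Let $m\geq1$, and let $w_0,\ldots,w_m$ be positive integers with greatest common divisor $1$.
Let ${\mathbb G}_m$ act on $\wh P=\A^{m+1}\setminus\{0\}$ with these weights. We write
$\cP=[\wh P/{\mathbb G}_m]$ for the quotient stack, which is a smooth orbifold, and $P$ for its
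coarse space. A hat denotes the inverse image in $\wh P$. The letter $U$ always denotes a dense
Zariski open subset of $P$ over which $\cP\to P$ is an isomorphism.
Weights other than $1$ are needed only in \S\ref{CM-sect}.

For $d\geq1$ let
\[
S_d\subset\bigoplus_{i=0}^mH^0(\P^1,\O(w_id))
\]
be the open set of tuples without common zero. A point $f\in S_d$ defines a morphism
$f:\P^1\to\cP$, which we call a {\it map of degree $d$}. The evaluation
$\ev:S_d\times\P^1\to\cP$ is smooth, since on a standard chart of $\P^1$ it lifts to the map
$(f,t)\mapsto f(t)\in\wh P$, which is linear and surjective in $f$. In particular a general $f$ avoids
any given closed substack of codimension $\geq2$.

\begin{lem}\label{degree-lem}
Let $T\to S_d$ be a smooth morphism, $W=T\times\P^1$, and $e:W\to\cP$ the evaluation.
For $\tau\in T$, the restriction of $\Omega^k_{W/\cP}$ to $C=\{\tau\}\times\P^1$ is a direct sum of
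line bundles of degree $\leq k$.
\end{lem}
\begin{pf}
Let $f$ be the image of $\tau$. There are exact sequences
\[
0\to T_{W/\cP}|_C\to(T_\tau T\ot\O)\op\O(2)\to f^*T_\cP\to0,\qquad
0\to\O\to\bigoplus_i\O(w_id)\to f^*T_\cP\to0.
\]
By the second, $T_\tau T\to H^0(f^*T_\cP)$ is onto. By the first, $H^1(T_{W/\cP}|_C)=0$. So
all summands of $T_{W/\cP}|_C$ have degree $\geq-1$.
\end{pf}

\subsection{Fundamental groups and tangencies}
\begin{lem}\label{pi1-lem}
Given $U$, the map $\pi_1(g^{-1}(U))\to\pi_1(U)$ is onto for general $g\in S_1$.
\end{lem}
\begin{pf}
Choose a dense open $S'\subset S_1$ over which $\ev^{-1}(U)$ is a topological fiber bundle, and
such that $g(\infty)\in U$ for $g\in S'$. Fix $g_0\in S'$. Let $\Lambda$ be the affine space of tuples
with the same leading coefficients as $g_0$, and let $M$ be the part of $\ev^{-1}(U)$ over
$S'\cap\Lambda$.

The map $\Lambda\times\A^1\to\A^{m+1}$, $(g,t)\mapsto g(t)$, becomes a coordinate
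projection when the constant coefficients of $g$ are replaced by $g(t)$ as coordinates.
Thus $M\cap\{t\ne\infty\}$ is a dense open subset of the product of $\wh U$ with an affine space,
and $\pi_1(M)\to\pi_1(U)$ is onto. The group $\pi_1(M)$ is generated by the images of the
fundamental groups of the fiber $g_0^{-1}(U)$ and of the section $t=\infty$. Evaluation contracts
this section to a point, and the lemma follows.
\end{pf}

Let $\Sigma\subset\cP$ be a reduced divisor and $\Sigma^\circ\subset\Sigma$ a smooth dense open
substack. We denote by $S_d^\circ$ the dense open set of maps which meet $\Sigma$ only in
$\Sigma^\circ$, and transversally.

\begin{lem}\label{tangent-lem}
Suppose $d\geq3$, and let $D$ be a component of $\Sigma^\circ$. There is a holomorphic family
$f_\lambda\in S_d$ over a disc with the following properties.
\begin{enumerate}
\item[$(1)$] $f_\lambda\in S^\circ_d$ for $\lambda\ne0$, and $f_0$ satisfies the conditions defining
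$S_d^\circ$ at every $t\neq0$.
\item[$(2)$] $f_0(0)\in D$, and near $(t,\lambda)=(0,0)$ the pull-back of $D$ has the equation
$(t-a(\lambda))^2=\lambda$ with $a$ holomorphic.
\end{enumerate}
\end{lem}
\begin{pf}
Fix a $1$-jet at $t=0$ which is tangent to $\wh D$, and consider the affine space of tuples with
this jet. All the degrees $w_id$ are $\geq3$. Hence in this space the second derivative at $0$
is arbitrary, and so is the $1$-jet at any given $t\ne0$. The $1$-jets which lie over the origin
of $\A^{m+1}$, or over $\Sigma\setminus\Sigma^\circ$, or are tangent to $\wh\Sigma$, have codimension
$\geq2$. So a general member $f_0$ has no such jet at any $t\neq0$, and it has contact of order
exactly $2$ with $D$ at $0$. Now move $f_0(0)$ transversally to $\wh D$. Weierstrass preparation
gives an equation $(t-a(\lambda))^2=b(\lambda)$ with $b(0)=0$ and $b'(0)\neq0$. Take $b$ as the parameter.
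\end{pf}

\section{Deligne Cohomology}
\subsection{Review from \cite{De1}, \cite{De2}, \cite{De3}}
We use the following theorems of Deligne.
\begin{description}
\item[(D1)] If $\pi$ is a smooth projective morphism of smooth varieties, then
$R\pi_*\Q\cong\bigoplus_cR^c\pi_*\Q[-c]$, and the local systems $R^c\pi_*\Q$ are semisimple
(\cite{De1}, \cite[4.2.6]{De2}).
\item[(D2)] In the same situation, the monodromy invariants in the cohomology of a fiber are the
image of the cohomology of any smooth compactification of the total space (\cite[4.1.1]{De2}).
\item[(D3)] Let $M$ be smooth projective and $E\subset M$ closed. The image of
$H^q(M)\to H^q(M\setminus E)$ is the part of weight $\leq q$. Its kernel is the Gysin image of the
cohomology of a resolution of $E$ (\cite[3.2.17]{De2}, \cite[8.2.8]{De3}).
\end{description}
For $M$ smooth projective we abbreviate $H^{2r}_\cD(M)=H^{2r}_\cD(M,\Q(r))$. There is an exact
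sequence
\[
0\lra J^r(M)\lra H^{2r}_\cD(M)\lra\Hdg^r(M)\lra0,
\]
where $\Hdg^r$ is the space of Hodge classes. The cycle map $\cl:\CH^r(M)\to H^{2r}_\cD(M)$ extends
$\Phi_M$ and is compatible with correspondences. A Hodge substructure $H\subset H^{2r-1}(M)$ defines
a subgroup $J(H)=H_\C/(F^rH_\C+H)$ of $J^r(M)$, and $J$ is an exact functor.

\subsection{Supports}
Let $E\subset M$ be closed. We say that an element of $H^{2r}_\cD(M)$ is {\it supported on $E$} if
it is a sum of Gysin images under morphisms $E'\to M$ with $E'$ smooth projective and with image
in $E$. Push-forward by a morphism $g$ takes classes supported on $E$ to classes supported on $g(E)$.

\begin{lem}\label{supp-lem}
\begin{enumerate}
\item[$(1)$] A class supported on $E$ is a Gysin image from any given resolution of $E$. Its pull-back
by a morphism $g:M'\to M$ of smooth projective varieties is supported on $g^{-1}(E)$.
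\item[$(2)$] A Hodge class which vanishes on $M\setminus E$ lifts to a Deligne class supported on $E$.
\item[$(3)$] If $H\subset H^{2r-1}(M)$ is a Hodge substructure which vanishes on $M\setminus E$, then
all elements of $J(H)$ are supported on $E$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $\iota:E'\to M$ have image in $E$. The map $g^*\iota_*$ is induced by a refined intersection
cycle on $E'\times_MM'\subset E'\times g^{-1}(E)$. With rational coefficients, this cycle lifts to the
product of $E'$ with any resolution of $g^{-1}(E)$. This proves (1), the first assertion being the
case $g=\mathrm{id}$. Assertions (2) and (3) follow from {\bf(D3)} and the semisimplicity of
polarizable Hodge structures.
\end{pf}

\section{Fibers of the Evaluation Map}\label{form-sect}
In this section $T$ is a smooth connected quasi-projective variety with a smooth morphism
$T\to S_d$. We put $W=T\times\P^1$ and write $e:W\to\cP$ for the evaluation. Choose smooth projective
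compactifications $\ol T$ and $\ol W$ such that the projection and the evaluation extend to morphisms
$\ol W\to\ol T$ and $\ol e:\ol W\to P$. We take $U$ so that $\ol e$ is smooth over $U$.
The relative dimension $N$ of $\ol e$ is larger than $d$.

\subsection{Square integrable sections}
Fix an integer $k$ with $0\leq k<d$. Let $\bH$ be the orthogonal complement of the invariant part
in the polarized variation of Hodge structure $R^k\ol e_*\Q$ on $U$. Let $F$ be its Hodge bundle of
type $(k,0)$, so that $F_y\subset H^0(\ol W_y,\Omega^k)$. Our aim is to prove $F=0$.

Embed $\ol W$ in a projective space, and let $\omega$ be a K\"ahler form in the hyperplane class. Let
$W'$ be the intersection of $\ol W$ with $N-k$ general hyperplanes, and shrink $U$ so that
$e':W'\to P$ is smooth over $U$, of relative dimension $k$. The Hodge norm on $F$ is
\begin{equation}\label{norm-eq}
\|\alpha\|^2=\bigg|\int_{\ol W_y}\alpha\wedge\ol\alpha\wedge\omega^{N-k}\bigg|
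=\bigg|\int_{W'_y}\alpha\wedge\ol\alpha\bigg|.
\end{equation}
By the weak Lefschetz theorem $\bH$ is a subvariation of $R^ke'_*\Q$, hence an orthogonal direct
summand of it. So $F$ is an orthogonal holomorphic direct summand of $e'_*\omega_{W'_U/U}$.

Let $g:M\to P$ be a morphism from a smooth variety such that $g^{-1}(U)$ is dense. We define $\cF_M$
to be the analytic sheaf on $M$ of those holomorphic sections of $g^*F$ over $g^{-1}(U)$ whose norm
is locally square integrable on $M$.

Choose a projective morphism $p:W'_M\to M$ with $W'_M$ smooth,
such that $p^{-1}g^{-1}(U)$ is dense and equals the pull-back of $W'_U$. A holomorphic form of top
degree extends across a proper analytic subset if and only if it is locally square integrable.
By Fubini's theorem, $p_*\omega_{W'_M/M}$ is therefore the sheaf of locally square integrable sections
of $g^*e'_*\omega_{W'_U/U}$. Consequently
\begin{equation}\label{summand-eq}
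\cF_M\text{ is a direct summand of }p_*\omega_{W'_M/M}.
\end{equation}
Thus $\cF_M$ is coherent and torsion free, and by flat base change it is compatible with smooth
pull-back. The sheaves $\cF_M$ for $M$ smooth over $\cP$ therefore define a coherent sheaf $\cF$ on
$\cP$. It is locally free outside a closed substack of codimension $\geq2$.

\begin{lem}\label{pos-lem}
For $f$ in a dense open subset of $S_d$, the bundle $f^*\cF$ is a direct sum of line bundles of degree
$\geq d$.
\end{lem}
\begin{pf}
First let $g\in S_1$ be general. Apply \eqref{summand-eq} to $M=S_1\times\P^1$, and use generic
smoothness and generic base change over $S_1$. We obtain a smooth projective $Z$ of dimension $k+1$
and a morphism $p:Z\to\P^1$, equal to the pull-back of $W'_U$ over $g^{-1}(U)$, such that $g^*\cF$ is a
direct summand of $p_*\omega_{Z/\P^1}$.

Let $t\in g^{-1}(U)$. By {\bf(D1)} and Lemma \ref{pi1-lem}, the
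local system $g^*\bH$ has no non-zero constant quotient. The Gysin map $H^k(Z_t)\to H^{k+2}(Z)$ is
invariant under monodromy, so it kills $\bH_{g(t)}$. Up to a constant, its $(k,0)$-component is the
second arrow in the residue sequence
\[
H^0(Z,\omega_Z(Z_t))\lra H^0(Z_t,\omega_{Z_t})\lra H^1(Z,\omega_Z).
\]
Hence every element of $F_{g(t)}$ is the value of a global section of
$p_*\omega_Z(Z_t)\cong(p_*\omega_{Z/\P^1})(-1)$. Projecting to the summand, we see that $(g^*\cF)(-1)$ is
generated at $t$ by global sections. So the summands of $g^*\cF$ have degree $\geq1$.

Now let $h:\P^1\to\P^1$ have degree $d$. The map $f=g\circ h$ lies in $S_d$, its image lies in the locus
where $\cF$ is locally free, and $H^1((f^*\cF)(-d-1))=0$. By semicontinuity the same holds on a dense
open subset of $S_d$.
\end{pf}

\begin{lem}\label{ext-lem}
The tautological map $e^*F\to\Omega^k_{W/\cP}$ on $e^{-1}(U)$ extends to a holomorphic map
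$e^*\cF\to\Omega^k_{W/\cP}$ on $W$.
\end{lem}
\begin{pf}
Let $M\to\cP$ be an \'etale chart with coordinates $y_1,\ldots,y_m$, and let $\alpha$ be a square
integrable section of $F$ on it. Put $W_M=W\times_\cP M$. This is \'etale over $W$, so $\omega$ pulls back to
a K\"ahler form on it. Over $U$ we have the holomorphic $(k+m)$-form
$\Psi=\alpha\wedge dy_1\wedge\cdots\wedge dy_m$ on $W_M$. Up to a constant, the square of its $L^2$-norm is
\[
\bigg|\int_{W_M}\Psi\wedge\ol\Psi\wedge\omega^{N-k}\bigg|,
\]
which is finite by \eqref{norm-eq}. So $\Psi$ extends holomorphically to $W_M$. Since $W_M\to M$ is
smooth, multiplication by $dy_1\wedge\cdots\wedge dy_m$ identifies $\Omega^k_{W_M/M}$ with a subbundle of
$\Omega^{k+m}_{W_M}$. Hence $\alpha$ extends as a relative $k$-form.
\end{pf}

\subsection{Holomorphic forms and cohomology in low degrees}
\begin{thm}\label{form-thm}
For $k<d$ and general $y\in P$, the map $H^0(\ol T,\Omega^k)\to H^0(\ol W_y,\Omega^k)$ is onto.
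\end{thm}
\begin{pf}
For $\tau$ in a dense subset of $T$, Lemmas \ref{degree-lem} and \ref{pos-lem} show that there is no
non-zero map $e^*\cF\to\Omega^k_{W/\cP}$ on $\{\tau\}\times\P^1$. So the map of Lemma \ref{ext-lem} is zero.
As $W\cap\ol W_y$ is dense in $\ol W_y$ for general $y$, this gives $F=0$. Thus all holomorphic $k$-forms
on $\ol W_y$ are monodromy invariant, and by {\bf(D2)} they come from holomorphic forms on $\ol W$.
The latter come from $\ol T$, because $\ol W$ is birational to $\ol T\times\P^1$.
\end{pf}

\begin{cor}\label{loc-cor}
Suppose $d\geq3$. There is a divisor $\Delta\subset\ol W$ such that the following holds for all
sufficiently small $U$. For every local system $V$ of $\Q$-vector spaces on $U$ and every $i\leq2$,
the groups $H^i(\ol W_U,V)$ and $H^i(\ol T\times U,V)$ have the same image in
$H^i(\ol W_U\setminus\Delta,V)$. If all the varieties and morphisms are defined over a countable
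algebraically closed field $k_0\subset\C$, then $\Delta$ and $U$ can be chosen over $k_0$.
\end{cor}
\begin{pf}
Choose prime divisors which span the N\'eron-Severi group of the geometric generic fiber of $\ol e$
over $k_0$, and let $\Delta$ be the closure of their images in $\ol W$. Let $\wt\Delta$ be a resolution of
$\Delta$. Take any $U$ over which $\ol e$ and $q:\wt\Delta\to P$ are smooth. Pull-back and the Gysin map give a
morphism
\[
K:=\bigoplus_bH^b(\ol T)\ot\Q_U[-b]\ \op\ q_*\Q[-2]\lra R\ol e_*\Q
\]
in the derived category of $U$. It is onto on cohomology sheaves in degrees $\leq2$. Indeed, this can
be checked at one very general point, where it follows from Theorem \ref{form-thm} and the Lefschetz
theorem on $(1,1)$-classes.

The complex $K$ is a sum of shifted local systems with finite monodromy. Hence a direct summand of $K$
maps isomorphically onto $\tau_{\leq2}R\ol e_*\Q$. It follows that $H^i(U,V\ot K)\to H^i(\ol W_U,V)$ is onto for
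$i\leq2$. The classes which come from $q_*\Q[-2]$ vanish outside $\Delta$.
\end{pf}

\section{Cycles on Very General Pull-backs}
\subsection{Pull-backs and vertical classes}
Let $Y$ be a smooth connected projective variety and $\pi:Y\to P$ a surjective morphism. The fibers
need not be connected. Let $f\in S_d$. A {\it pull-back of $Y$ along $f$} is a smooth projective
variety $X$ with morphisms
\[
p:X\lra\P^1,\qquad u:X\lra Y,\qquad\pi\circ u=f\circ p,
\]
such that $X\to\P^1\times_PY$ is an isomorphism over a dense open subset of $\P^1$ and every component
of $X$ dominates $\P^1$. A Deligne class on $X$ is {\it vertical} if it is supported on a finite union
of fibers of $p$. For $r=2$ the vertical classes are the classes of cycles contained in fibers, by
Lemma \ref{supp-lem} (1) and the equality $H^2_\cD=\Pic\ot\Q$.

\subsection{Main theorem}
\begin{thm}\label{main}
Let $d\geq3$, let $f\in S_d$ be very general, and let $X$ be any pull-back of $Y$ along $f$. For every
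$r$ and every $z\in\CH^r(X)$ there are $\eta\in H^{2r}_\cD(Y)$ and a vertical class $v$ such that
\[
\cl(z)=u^*\eta+v.
\]
\end{thm}
\begin{pf}
{\it Step 1: spreading out.}
Let $k_0\subset\C$ be a countable algebraically closed field over which $Y$ and $\pi$ are defined. We
assume that the coefficients of $f$ are algebraically independent over $k_0$. Then there are, over $k_0$, a
smooth connected affine variety $T$, a smooth morphism $T\to S_d$, a smooth projective family $\cX\to T$
with morphisms to $W=T\times\P^1$ and to $Y$, and a cycle $Z$ on $\cX$, which specialize to $(f,X,p,u,z)$
at a point $\tau\in T(\C)$ generic over $k_0$.

We use the notation of \S\ref{form-sect}, with
$\ol T\setminus T$ a simple normal crossing divisor. Let $\ol\cX$ be a smooth projective compactification
of $\cX$ which maps to $\ol T\times Y$. Take $U$ and $\Delta$ over $k_0$ as in Corollary \ref{loc-cor}, with $\pi$
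smooth over $U$. Choose a dense affine open subset $W^\circ\subset e^{-1}(U)\setminus\Delta$, defined over $k_0$,
such that the part of $\cX$ over it is
\[
\cX^\circ=W^\circ\times_UY_U .
\]
Since $\tau$ is generic, $X\cap\cX^\circ$ is the complement of finitely many fibers in $X$.

Cut $\ol T$ by general hyperplanes through $\tau$ to obtain a smooth connected closed curve $T_1\subset T$
containing $\tau$. These hyperplanes are transversal to $\ol T$ and to the strata of its boundary. So
$\pi_1(T_1)\to\pi_1(T)$ is onto, by the Lefschetz theorem for quasi-projective varieties
\cite[Part II, 1.2]{GM}. We denote restriction to $T_1$ by the subscript $1$. Note that $W_1^\circ$ is an
affine surface.

\smallskip
{\it Step 2: for every $q$, the groups $H^q(\ol\cX)$ and $H^q(\ol T\times Y)$ have the same image in
$H^q(\cX_1^\circ)$.}
Fix a decomposition $R\pi_*\Q\cong\bigoplus V_c[-c]$ on $U$ as in {\bf(D1)}. For a variety $M$ over $U$ it gives
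\[
H^q(M\times_UY_U)=\bigoplus_{i+c=q}H^i(M,V_c),
\]
functorially in $M$. Apply this to $W_1^\circ\to\ol W_U\to\ol T\times U$. For $i\geq3$ we have
$H^i(W_1^\circ,V_c)=0$, and for $i\leq2$ we have Corollary \ref{loc-cor}. So $H^q(\ol W_U\times_UY_U)$ and
$H^q(\ol T\times Y_U)$ have the same image in $H^q(\cX_1^\circ)$.

Let $\xi\in H^q(\ol\cX)$. Its restriction to $\cX^\circ$ has weight $q$. By {\bf(D3)} it extends to every smooth
compactification of $\cX^\circ$, hence to $\ol W_U\times_UY_U$. Therefore $\xi|_{\cX_1^\circ}$ comes from
$H^q(\ol T\times Y_U)$. By strictness of the weight filtration it comes from a class of weight $q$, and by
{\bf(D3)} again it comes from $H^q(\ol T\times Y)$. This proves the claim. In other words
\begin{equation}\label{main-eq}
H^q(\ol T\times Y)\op K^q\lra H^q(\ol\cX)\quad\text{is onto},
\end{equation}
where the Hodge substructure $K^q$ is the kernel of $H^q(\ol\cX)\to H^q(\cX_1^\circ)$.

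\smallskip
{\it Step 3: restriction to $X$.}
Let $\zeta\in H^{2r}_\cD(\ol\cX)$ be the class of the closure of $Z$. Let $\ol\cX_1$ be a smooth projective
compactification of $\cX_1$ which maps to $\ol\cX$. For $q=2r$, the map \eqref{main-eq} is onto on Hodge
classes. By Lemma \ref{supp-lem} (2) there are $\eta_1\in H^{2r}_\cD(\ol T\times Y)$ and a class $v_1$ on $\ol\cX_1$,
supported on $\ol\cX_1\setminus\cX_1^\circ$, such that
\[
(\zeta-\eta_1)|_{\ol\cX_1}-v_1\in J^r(\ol\cX_1).
\]
Restrict this to $X$. The class $\zeta$ becomes $\cl(z)$, the class $\eta_1$ becomes an element of
$u^*H^{2r}_\cD(Y)$, and $v_1$ becomes vertical by Lemma \ref{supp-lem} (1). What remains lies in $J(I)$,
where $I$ is the image of $H^{2r-1}(\ol\cX_1)$ in $H^{2r-1}(X)$.

The space $I$ is fixed by $\pi_1(T_1)$, hence by $\pi_1(T)$. By {\bf(D2)} and \eqref{main-eq},
\[
I\subset u^*H^{2r-1}(Y)+K^{2r-1}|_X .
\]
The second summand vanishes on $X\cap\cX^\circ$. By Lemma \ref{supp-lem} (3), each element of $J(I)$ is the
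sum of an element of $u^*J^r(Y)$ and a vertical class.
\end{pf}

\section{Abel-Jacobi Images}
\subsection{Hypersurfaces in $\P^1\times\P^{2r-1}$}\label{hyp-sect}
Let $r\geq2$ and $n\geq3$, and put
\[
\kappa=(r-1)(n-2).
\]
Let $P$ be the projective space of hypersurfaces of degree $n$ in $\P^{2r-1}$, and $Y\to P$ the
universal hypersurface. A point $f\in S_d$ is an equation of bidegree $(d,n)$. For general $f$ it
defines a smooth hypersurface $X$, which is a pull-back of $Y$. We write $h$ for the hyperplane class
of $\P^{2r-1}$. The following facts of Noether-Lefschetz type are standard (cf. \cite{Gr1}, \cite{Vo2}).

\begin{lem}\label{NL-lem}
\begin{enumerate}
\item[$(1)$] If $\kappa\geq3$, the smooth members of $P$ with a non-zero primitive Hodge class of degree
$2r-2$ form a countable union of analytic subsets of codimension $\geq2$.
\item[$(2)$] Suppose $\kappa\geq2$. Let $\wt Y_y$ be the blow-up of a very general singular member at its
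node, with exceptional divisor $E$. Then $H^{2r-2}_\cD(\wt Y_y)$ is spanned by $h^{r-1}$ and $E^{r-1}$.
\end{enumerate}
\end{lem}
\begin{pf}
(1) Let $R$ be the Jacobian ring of a smooth member. Its socle has degree $2r(n-2)$. The Hodge class
corresponds to some $\gamma\neq0$ in $R_{r(n-2)}$, and the tangent space to its Hodge locus is the kernel
$K\subset\C[x]_n$ of multiplication by $\gamma$ in $R$ (\cite[Chapters 5, 6]{Vo2}). The space $K$ has no base
point, as it contains the part of degree $n$ of the Jacobian ideal.

Suppose that $K$ has codimension $\leq1$. Then $K\cdot\C[x]_1=\C[x]_{n+1}$. Indeed, a non-zero functional
killing this product would have proportional contractions with all the variables. It would then be a
multiple of evaluation at a point, and this would be a base point of $K$. So $\gamma$ kills $R_a$ for all $a>n$.
Since $r(n-2)=n+\kappa-2>n$, this contradicts Macaulay duality.

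(2) The variety $\wt Y_y$ is a very general member of the very ample system $|nh-2E|$ on the blow-up
of $\P^{2r-1}$ at a point. So $H^{2r-3}(\wt Y_y)=0$. The vanishing cohomology is irreducible under monodromy
(\cite[Chapter 3]{Vo2}), and its Hodge classes form a subrepresentation. If there were a non-zero one,
$H^{2r-2}(\wt Y_y)$ would be of type $(r-1,r-1)$.

On the other hand, a smoothing of the node has a semistable model whose
special fiber is $\wt Y_y$ glued to a quadric along an odd dimensional quadric. Hence $h^{r,r-2}(\wt Y_y)$
equals the corresponding Hodge number of a smooth member, which is $\dim R_{\kappa-2}\neq0$.
\end{pf}

\begin{thm}\label{hyp-thm}
Let $X\subset\P^1\times\P^{2r-1}$ be a very general hypersurface of bidegree $(d,n)$ with $d\geq3$.
\begin{enumerate}
\item[$(1)$] If $\kappa\geq3$, then $\Phi_X:\CH^r(X)_{\hom}\to J^r(X)$ is zero.
\item[$(2)$] If $(r,n)=(2,4)$ or $(3,3)$, then $\Image\Phi_X$ is spanned by the classes of cycles with
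primitive cohomology class on the smooth fibers $X_t$.
\end{enumerate}
\end{thm}
\begin{pf}
Since $Y$ is a projective bundle over $\P^{2r-1}$, the space $u^*H^{2r}_\cD(Y)$ is spanned by $h^r$ and
$h^{r-1}[X_t]$. The singular fibers of $X$ are very general singular members of $P$. By Lemma
\ref{NL-lem} (2), a class supported on one of them is a multiple of $h^{r-1}[X_t]$, because $E$ is
contracted to a point in $X$. For a smooth fiber we have $H^{2r-2}_\cD(X_t)=\Hdg^{r-1}(X_t)$. So Theorem
\ref{main} gives
\[
\cl(z)=a\,h^r+b\,h^{r-1}[X_t]+\sum_tv_t ,
\]
where $v_t$ is the Gysin image of a primitive Hodge class on a smooth fiber.

By the weak Lefschetz theorem $H^{2r-2}(X)$ is spanned by $h^{r-1}$ and $h^{r-2}[X_t]$. Pairing with these
classes shows that each $v_t$ is homologically trivial, and that $a=b=0$ if $z$ is homologically trivial.
If $\kappa\geq3$, a very general $f$ avoids the loci in Lemma \ref{NL-lem} (1), so all $v_t$ are zero. In
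case (2) the $v_t$ are algebraic, by the Lefschetz theorem on $(1,1)$-classes and by the Hodge conjecture
for cubic fourfolds \cite{Zu}.
\end{pf}

\subsection{Quartic K3 fibrations}\label{K3-sect}
Let $(r,n)=(2,4)$. The period map of smooth quartics is a submersion. Hence the smooth quartics of
Picard number $\geq2$ fill countably many irreducible divisors $D\subset P$, the {\it Noether-Lefschetz
divisors}, and Picard number $\geq3$ occurs in codimension $2$. There are infinitely many $D$.

For a very general member of $D$, the lattice $h^\perp\subset\Pic$ has two generators $\pm v$. They define an
\'etale double cover $\wt D$ of a smooth dense open subset $D^\circ\subset D$. We call $D$ {\it oriented} if this
cover splits, that is, if the generic quartic of $D$ has Picard number $2$ over $\C(D)$.

For very general $f$ and $t\in f^{-1}(D)$, let $v_t\in\Pic(X_t)$ be one of the two generators. When $D$ is
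oriented we take all $v_t$ in the same component of $\wt D$. The $v_t$ form a basis of
$\bigoplus_t\Pic(X_t)_{\mathrm{prim}}\ot\Q$, where the sum is over the smooth fibers.

\begin{thm}\label{K3-thm}
Let $X\subset\P^1\times\P^3$ be a very general hypersurface of bidegree $(d,4)$ with $d\geq3$. Then
$\Image\Phi_X$ is spanned by the $\Phi_X(v_t)$, and a basis of the relations among them is
\[
\sum_{t\in f^{-1}(D)}\Phi_X(v_t)=0\qquad(D\text{ oriented}).
\]
\end{thm}
\begin{pf}
The classes span by Theorem \ref{hyp-thm}. If $D$ is oriented, a non-zero multiple of $v$ is the class
of a divisor on the generic fiber over $D$. Its closure is a cycle on $Y$, whose pull-back to $X$ is a
non-zero multiple of $\sum v_t$. This pull-back is a homologically trivial combination of $h^2$ and
$h[X_t]$, so it is zero. It remains to show that there are no other relations.

Fix finitely many divisors $D$, and let $\Sigma$ be their union with the discriminant. Choose $\Sigma^\circ$
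so that its part in each $D$ lies in $D^\circ$, and its part in the discriminant consists of quartics with one
node. The corresponding spaces $\bigoplus\Q v_t$ form a local system $\bL$ on $S_d^\circ$. Each local
section of $\bL$ defines a normal function. The sections whose normal function vanishes identically
form a local subsystem $\bK$. At a very general $f$, the fiber of $\bK$ is the space of relations.

Take a family $f_\lambda$ for $D$ as in Lemma \ref{tangent-lem}, and put $\lambda=s^2$ and
$t_\pm=a(\lambda)\pm s$. The corresponding threefolds form a smooth family over the whole disc, and their
fibers near $t=0$ are smooth. Let $v$ be the flat continuation of either generator at $f_0(0)$. It gives
classes $v_{t_+}$ and $v_{t_-}$. The monodromy around $\lambda=0$ exchanges them and fixes the other basis
vectors of $\bL$. We claim that
\begin{equation}\label{K3-eq}
v_{t_+}-v_{t_-}\notin\bK .
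\end{equation}
The canonical bundle of $X$ is $p^*\O(d-2)$. So there is a holomorphic family of holomorphic $3$-forms
$\Omega_\lambda=dt\wedge\omega_{t,\lambda}$ with $\omega_{0,0}\neq0$. Since the period map is a submersion, the function
$\int_v\omega_{t,\lambda}$ is a unit times $(t-a(\lambda))^2-\lambda$. The cycle $v_{t_+}-v_{t_-}$ bounds the chain
swept out by $v$ over the segment $[t_-,t_+]$, together with chains in the two fibers, on which
$\Omega_\lambda$ vanishes. Its Abel-Jacobi integral is therefore
\[
I(s)=\int_{t_-}^{t_+}\bigg(\int_v\omega_{t,\lambda}\bigg)dt=c\,s^3+O(s^4),\qquad c\neq0 .
\]
If \eqref{K3-eq} were false, each $I(s)$ would be the integral of $\Omega_{s^2}$ over a rational homology
class. One class would serve for uncountably many $s$, hence for all $s$. Then $I$ would be an even
function of $s$, which it is not. This proves \eqref{K3-eq}.

Let $D'$ be a connected component of $\wt D$. Consider the triples $(f,t,t')$ with $f\in S_d^\circ$ and
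$t\ne t'$, together with lifts of $f(t)$ and $f(t')$ to $D'$. They form a finite \'etale cover of $S_d^\circ$.
This cover is irreducible, because for fixed $t\neq t'$ the map $f\mapsto(f(t),f(t'))\in\A^{m+1}\times\A^{m+1}$
is linear and surjective. So monodromy is transitive on the pairs $(v_t,v_{t'})$ which lie in $D'$.
Thus for each such pair $v_t-v_{t'}\notin\bK$, and some monodromy element exchanges $v_t$ and $v_{t'}$
and fixes the other basis vectors.

Let an element of $\bK$ have coefficients $c_t$ and $c_{t'}$ on such a pair. Then
$(c_t-c_{t'})(v_t-v_{t'})\in\bK$, and hence $c_t=c_{t'}$. If $D$ is oriented, the coefficients are therefore
constant on $f^{-1}(D)$. If it is not, we may also replace $v_{t'}$ by $-v_{t'}$, so the coefficients are zero.
\end{pf}

\begin{rem}\label{sharp}
{\rm
Theorem \ref{main} fails for $d=2$, as one sees by Mumford's method \cite{Mu}. Let $X$ be the Calabi-Yau
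threefold $G_0+tG_1+t^2G_2=0$, where the $G_i$ are quartics. A common zero $x$ of the $G_i$ gives a section
$\ell_x$. Let $x'\neq x$ be another common zero.

If the theorem held, $\cl(\ell_x-\ell_{x'})$ would be vertical,
since this cycle has degree $0$ over $\P^1$. There are only countably many vertical classes. So over some
generically finite cover $T$ of the irreducible variety of triples $(f,x,x')$, there would be a family $Z$
of vertical cycles such that $\ell_x-\ell_{x'}-Z$ has zero normal function. Its cohomology class would lie in
the second step of the Leray filtration over $T$.

Restrict to a small open set $W^\circ\subset T\times\P^1$ which avoids the image of $Z$, and project to
$H^2(W^\circ,V)$, where $V$ is the primitive part of $R^2\pi_*\Q$. The second step of this group is zero, because
$V$ has no invariants on the fibers of $W^\circ\to T$. Restricting further to the fiber $W_y^\circ$ over a general
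$y\in P$, we find $x^*\omega=x'^*\omega$ for the holomorphic $2$-form $\omega$ of $Y_y$. This is absurd, since
$(x,x'):W^\circ_y\to Y_y\times Y_y$ is dominant.
}
\end{rem}

\subsection{Fiber squares of elliptic surfaces and CM cycles}\label{CM-sect}
Let $(w_0,w_1)=(2,3)$, so that $P$ is the $j$-line, and let $d=2\chi$ with $\chi\geq2$. A very general
$f=(A,B)\in S_d$ defines an elliptic surface
\[
\cE:\ y^2=x^3+A(t)x+B(t)
\]
with $\chi(\O_\cE)=\chi$ and with $12\chi$ nodal fibers. Let $X$ be the blow-up of the $12\chi$ nodes of
$\cE\times_{\P^1}\cE$. Let $C\subset\P^1$ be the set of $t$ with smooth fiber $E_t$, and $V$ the local system
$H^1(E_t)$ on $C$.

Suppose that $E_t$ has CM by the order of discriminant $-\delta$. Let $\alpha$ be the endomorphism which acts
by $i\sqrt\delta$ on the tangent space. The {\it CM cycle} (cf. \cite{Sc}) is the difference of graphs
\[
z_t=\Gamma_\alpha-\Gamma_{-\alpha}\quad\text{on }E_t\times E_t\subset X .
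\]
The group $G=\{\pm1\}^2\rtimes{\mathfrak S}_2$ acts on $X$. Let $\ve\in\Q[G]$ be the projector for the character
which is $-1$ on the two inversions and on the transposition. Then $\ve H^*(E_t^2)=\Sym^2V_t$.
The space $\ve(\Pic(E_t^2)\ot\Q)$ is $\Q z_t$ if $E_t$ has CM, and it is zero otherwise.

\begin{lem}\label{CM-lem}
\begin{enumerate}
\item[$(1)$] $H^3(X)\to H^3(X_C)$ is injective, $\ve$ is the identity on $H^3(X)$, and $\ve H^4(X)=0$.
In particular each $z_t$ is homologically trivial.
\item[$(2)$] The projector $\ve$ kills the classes in $H^4_\cD(X)$ supported on singular fibers. It maps the
vertical classes onto the span of the $\cl(z_t)$.
\end{enumerate}
\end{lem}
\begin{pf}
A singular fiber has two components, both stable under $G$. One is the exceptional quadric. The
normalization of the other is $\P^1\times\P^1$ blown up at the four points of $\{0,\infty\}^2$.

(1) These surfaces have $H^1=0$, so the injectivity follows from {\bf(D3)}. Since $V$ has no invariants,
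\[
H^3(X_C)=H^1(C,\Sym^2V)\op H^1(C)(-1)^{\op3}.
\]
The second summand has weight $4$, so $H^3(X)$ maps to the first, on which $\ve=1$. Next,
$\ve H^2(X_C)=H^0(C,\Sym^2V)=0$, and $\ve$ kills the classes of the components of fibers. Hence
$\ve H^2(X)=0$, and $\ve H^4(X)=0$ by duality.

(2) A node has the local equation $x_1y_1=x_2y_2$, and the transposition preserves the plane $x_1=x_2=0$.
So the transposition acts trivially on the Picard group of the quadric. On the other surface, the classes on
which both inversions act by $-1$ are the multiples of the alternating sum
$e_{00}-e_{0\infty}-e_{\infty0}+e_{\infty\infty}$ of exceptional curves, and the transposition fixes this sum.
Thus $\ve$ kills both Picard groups. The second assertion follows from the first and from the description of
$\ve(\Pic(E_t^2)\ot\Q)$.
\end{pf}

\begin{thm}\label{CM-thm}
Let $\chi\geq2$ and let $\cE$ be very general. Then $\Image\Phi_X\subset J^2(X)$ is spanned by the
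$\Phi_X(z_t)$, and a basis of the relations among them is
\[
\sum_{j(E_t)=j_0}\Phi_X(z_t)=0\qquad(j_0\text{ a CM value}).
\]
\end{thm}
\begin{pf}
Let $M$ be the fine moduli space of elliptic curves with a point of order $4$. Let $Y$ be a
$G$-equivariant smooth projective compactification of the fiber square of its universal curve, with a
morphism $\pi:Y\to P$. Let $Y_\infty$ be the fiber over $j=\infty$. We write $V$ also for the local system of the
universal curve.

We have $\ve H^4(Y\setminus Y_\infty)=H^2(M,\Sym^2V)=0$, as $M$ is affine. The image of $\ve H^3(Y)$ in
$H^3(Y\setminus Y_\infty)$ is the parabolic part of $H^1(M,\Sym^2V)$. This is zero by the Eichler-Shimura
isomorphism, because $\Gamma_1(4)$ has no cusp form of weight $4$. By Lemma \ref{supp-lem},
\begin{equation}\label{CM-eq}
\text{every class in }\ve H^4_\cD(Y)\text{ is supported on }Y_\infty .
\end{equation}

Let $C''\to C$ be the \'etale cover of degree $12$ which parametrizes the points of order $4$ on $E_t$, and
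put $C'=C''/\{\pm1\}$. The classifying map $C''\to M$ factors through $C'$, and $C'$ is birational to
$\P^1\times_PM$. Choose $G$-equivariant smooth projective compactifications
\[
X'\supset C'\times_M(Y\setminus Y_\infty),\qquad X''\supset C''\times_M(Y\setminus Y_\infty)=C''\times_CX_C,
\]
with equivariant morphisms
\[
X\overset{\mu}{\longleftarrow}X''\overset{\rho}{\lra}X'\overset{u}{\lra}Y,
\]
such that $X'$ is a pull-back of $Y$ along $f$. Over $C$, the map $\mu$ is \'etale of degree $12$, and $\rho$ is an
\'etale double cover whose involution covers the automorphism $(-1,-1)$ of $X_C$. By Lemma
\ref{CM-lem} (1), the operator $\mu_*\rho^*\rho_*\mu^*$ is multiplication by $24$ on $H^3(X)$, hence on $J^2(X)$.

Let $z\in\CH^2(X)_{\hom}$. As $d=2\chi\geq4$, Theorem \ref{main} gives $\cl(\rho_*\mu^*z)=u^*\eta+v$ with $v$
vertical. Therefore
\[
24\,\cl(z)=24\,\ve\,\cl(z)=\mu_*\rho^*u^*(\ve\eta)+\ve\mu_*\rho^*v .
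\]
The right hand side is vertical by \eqref{CM-eq} and Lemma \ref{supp-lem} (1). By Lemma \ref{CM-lem} (2), the
class $\cl(z)=\ve\,\cl(z)$ lies in the span of the $\cl(z_t)$.

Now let $j_0$ be a CM value, and let $z_0$ be the CM cycle on $Y$ over a point of $M$ above $j_0$. By
\eqref{CM-eq}, the class of $\mu_*\rho^*u^*z_0$ is supported on singular fibers, so $\ve$ kills it. The map
$C''\to M$ is unramified above $j_0$, since $f$ is transversal to the corresponding point of $\cP$. So over $C$
this cycle is a positive multiple of $\sum_{j(E_t)=j_0}z_t$. Applying $\ve$ and Lemma \ref{CM-lem} (2), we obtain
the stated relation.

Finally we apply the monodromy argument in the proof of Theorem \ref{K3-thm}. The divisors $D$ are now the
CM points of $\cP$, with irreducible cones $\wh D$, and the discriminant is the point $j=\infty$. Each $D$ is
oriented by our choice of $\alpha$. That argument used three geometric facts, and they hold here too.
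\begin{itemize}
\item The threefolds form a smooth family over the disc of Lemma \ref{tangent-lem}, since
$4A^3+27B^2$ has simple roots there.
\item The $3$-form $dt\wedge dx_1/y_1\wedge dx_2/y_2$ is holomorphic on $X$, and it does not vanish along the
fiber $t=0$.
\item The period of $dx_1/y_1\wedge dx_2/y_2$ over the flat continuation of $z_t$ vanishes to first order
along $D$. Indeed it is a unit times $(\theta-\theta_0)(\theta-\ol\theta_0)$, where $\theta$ is the period ratio of the
elliptic curve and $\theta_0$ is its CM value, and $\theta$ is an \'etale coordinate on $\cP$.
\end{itemize}
Hence the coefficients of any relation are constant on each set $\{t\mid j(E_t)=j_0\}$.
\end{pf}

\end{document}
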